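\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newenvironment{proof}{\par\noindent{\bf Proof: }}{\hfill$\Box$\par\medskip}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\ext}{\mathsf e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{A Banach space with the Lipschitz extension property for Hilbert
space valued maps and without Markov type 2}
\author{Claude}
\date{Autonomous unpublished manuscript}
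\maketitle

\begin{abstract}
We construct a separable Banach space $X$ which fails Markov type 2,
although every Lipschitz map from an arbitrary subset of $X$ into a Hilbert
space has a Lipschitz extension to $X$. Hence the converse of Ball's
extension theorem for Hilbert space targets is false, even among Banach
spaces. Maps with values in $L_p$, $1\le p\le2$, extend as well.

We also show that $X$ is of type 2 and that it has an equivalent
$p$-uniformly smooth norm for every $1<p<2$.
\end{abstract}

\section*{Introduction}

In 1992 Ball \cite{Ba} showed that Lipschitz maps from subsets of a metric
space of Markov type 2 into a Hilbert space extend to the whole space, the
Lipschitz constant growing by a bounded factor only. This is the nonlinear
counterpart of Maurey's theorem \cite{Ma} for spaces of type 2. It applies
to 2-uniformly smooth Banach spaces, trees and hyperbolic groups
\cite{NPSS}, to doubling spaces and planar graphs \cite{DLP}, and to
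Alexandrov spaces of nonnegative curvature \cite{Oh}. It thereby unifies
extension theorems which were first found by quite different methods; see
\cite{MN}. One is led to ask whether Markov type 2 is also necessary. An
affirmative answer would identify the class of all spaces with this
extension property, which is denoted by $S(\ell_2)$ in \cite{Na}. As far as
we know, the question has been open for metric spaces as well as for Banach
spaces.

Our main result is that the answer is negative. There is an $\ell_2$-sum $X$
of finite dimensional spaces which has the Lipschitz extension property for
Hilbert space valued maps and fails Markov type 2. By a recent theorem of
Naor \cite{Na} it then has the extension property for maps into $L_p$,
$1\le p\le2$, too.

It was recently proved in \cite{OA} that nontrivial Markov type implies
superreflexivity. Thus James' nonreflexive space of type 2 \cite{Ja} fails
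Markov type 2, but this argument gives no Lipschitz extension property. Our
space fails Markov type 2 for a different reason: it is superreflexive, of
type 2, and of Markov type $p$ for every $p<2$.

The summands of $X$ are spaces of functions on the edges of graphs of large
girth. We mark a sparse random set of pairs of vertices and give a large
norm to the long paths which contain no marked pair. The simple random walk
usually follows such a path, and this destroys Markov type 2. On the other
hand, an arbitrary reversible chain in $X$ can be conditioned on the rare
event that all long paths appearing in its displacement are broken up by
marked pairs. The displacement then has small norm, while Hilbert space
valued functions hardly notice the conditioning. This turns out to be enough
for extension.

Several ingredients are borrowed. The passage from extension to Markov
chains is Ball's \cite{Ba}. The forward and backward martingales are those of
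Lyons and Zheng \cite{LZ}, as used in \cite{NPSS}, and large girth was played
against Markov type in \cite{LMN}. Norms which are the maximum of a given
norm and a multiple of a Hilbert norm go back to Rosenthal \cite{Ro}, and
were applied to linear extension problems by Casazza and Nielsen \cite{CN}.
Joining the pieces of a random walk along a pseudorandom graph is the idea of
the generator of Impagliazzo, Nisan and Wigderson \cite{INW} and of the
derandomized square of Rozenman and Vadhan \cite{RV}; see also \cite{HPV}.

Ball's theorem holds for all 2-uniformly convex targets. We do not know
whether extension into all of these forces Markov type 2.

The paper is organized as follows. Section 1 shows that the displacement of
a reversible chain cannot be aligned with a path which is known in advance,
unless its steps are aligned with paths. Section 2 contains the construction
of $X$ and the proof of the main result. The type and smoothness of $X$ are
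treated in Section 3.

\setcounter{section}{-1}
\section{Notation and Preliminaries}

All Banach spaces are real. Hilbert norms are written $|\cdot|$, and $\#W$ is
the cardinality of a set $W$. The letter $C$ denotes absolute constants which
may change from line to line.

For metric spaces $M$ and $Y$ we let $\ext(M,Y)$ be the infimum of those $K$
for which every Lipschitz map $f$ from a subset of $M$ into $Y$ has an
extension to $M$ with Lipschitz constant at most $K\,\mathrm{Lip}(f)$.

By a {\em chain} we mean a stationary reversible Markov chain
$(Z_s)_{s=0}^T$ on a finite set $\Omega$, with transition matrix $P$ and
strictly positive stationary distribution $\pi$. A Banach space $X$ has
{\em Markov type} $p$ if there is a $K$ so that
\[
\E\|x(Z_T)-x(Z_0)\|^p\le K^p\,T\,\E\|x(Z_1)-x(Z_0)\|^p
\]
for all chains and all $x\colon\Omega\to X$. The least such $K$ is $M_p(X)$.

For Hilbert space valued functions on $\Omega$ we write $(f,f')$ and
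$\|f\|_\pi$ for the inner product and norm of $L_2(\pi)$, and we put
\[
\nabla f=f(Z_1)-f(Z_0),\qquad \cE(f)=T\,(f-Pf,f)=\tfrac T2\,\E|\nabla f|^2 .
\]

A {\em form} is an antisymmetric function $b$ from $\Omega\times\Omega$ into
a Hilbert space which vanishes where $P$ does. It is {\em normalized} if
$|b|\le T^{-1/2}$ everywhere. For an interval $I=[u,v]\subseteq[0,T]$ with
integer endpoints we put $|I|=v-u$ and
\[
Z_I^-=Z_u,\qquad Z_I^+=Z_v,\qquad S_I=S_I(b)=\sum_{u\le s<v}b(Z_s,Z_{s+1}),
\]
and we abbreviate $S(b)=S_{[0,T]}(b)$. Let
$d(\omega)=\sum_{\omega'}P(\omega,\omega')b(\omega,\omega')$. Then
\begin{equation}\label{LZ}
2S_I=\sum_{u\le s<v}\big(b(Z_s,Z_{s+1})-d(Z_s)\big)
-\sum_{u\le s<v}\big(b(Z_{s+1},Z_s)-d(Z_{s+1})\big)+d(Z_u)-d(Z_v).
\end{equation}
The terms of the first sum are martingale differences for the chain, and
those of the second are martingale differences for the reversed chain.
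Burkholder's inequality in Hilbert space therefore gives, for normalized $b$,
\begin{equation}\label{mom}
\big(\E|S_I|^6\big)^{1/6}\le C\,(|I|/T)^{1/2}.
\end{equation}

We shall use the following consequence of Azuma's inequality. Suppose that
each of the real random variables $Y_1,\dots,Y_m$ is a sum of martingale
differences bounded by constants whose squares add up to at most $\sigma^2$.
Then
\begin{equation}\label{max}
\E\max_i Y_i^2\le C\sigma^2\log(2m).
\end{equation}

A {\em product test} is a function
$\chi=\prod_{s<T}\chi_s(Z_s,Z_{s+1})$ on the set $\Omega^{T+1}$ of
trajectories, where the $\chi_s$ are complex valued with $|\chi_s|\le1$. For
probability measures $\nu,\nu'$ on $\Omega^{T+1}$ let
\[
\Delta(\nu,\nu')=\sup\{|\E_\nu\chi-\E_{\nu'}\chi| : \chi\ \mbox{is a product test}\}.
\]
If $Y=\sum_{s<T}h_s(Z_s,Z_{s+1})$, with arbitrary functions $h_s$ into a
Hilbert space, then
\begin{equation}\label{gauss}
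\big|\E_\nu\exp(-|Y|^2)-\E_{\nu'}\exp(-|Y|^2)\big|\le\Delta(\nu,\nu').
\end{equation}
Indeed, the values of the $h_s$ span a finite dimensional space. There
$\exp(-|y|^2)$ is a Gaussian average of the characters
$\exp(i\ip{\xi}{y})$, and each $\exp(i\ip{\xi}{Y})$ is a product test.

\section{Some basic results on reversible chains and paths}

Throughout this section $t\ge3$ is an integer and $G$ is a finite graph of
girth larger than $2t$ with vertex set $V$. A {\em path} is an oriented walk
in $G$ without backtracking whose length is between $0$ and $t$. Subpaths
inherit the orientation. By the girth assumption a path is determined by its
initial and terminal vertices. Consequently the common edges of two paths
form a single subpath of each.

Let $H$ be the Hilbert space of antisymmetric real functions on the oriented
edges of $G$, where $|x|^2=\sum x(e)^2$ and each edge is counted once. We
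identify a path $\gamma$ with its signed indicator function in $H$, so that
$|\gamma|\le\sqrt t$. We fix a family $\cA$ of paths, called
{\em admissible}, which contains the paths of length $0$ and is closed under
reversal and under taking subpaths. It defines the seminorm
\[
N(x)=t^{-1/2}\max_{\gamma\in\cA}\ip{x}{\gamma}\le|x| .
\]
Finally we fix a number $\e$, a chain and a normalized $H$-valued form $b$
with
\begin{equation}\label{standing}
t^{-1/2}\le\e\le1/\log t,\qquad T\ge t,\qquad N(b)\le\e\,T^{-1/2}\ \mbox{everywhere}.
\end{equation}
The first lemma estimates the mean displacement.

\begin{lemma}\label{drift}
For $0\le s\le T$ let $D_s(\omega)=\E(S_{[0,s]}\mid Z_0=\omega)$. Then
$\E N(D_s(Z_0))\le C\e^{1/4}$.
\end{lemma}

\begin{proof}
Put $\Lambda=(1+T)\,\mathrm{Id}-TP$. Its inverse $R$ is a stochastic matrix
which is selfadjoint on $L_2(\pi)$. Let $y=R(Td)$. Then
\[
D_s=\sum_{u<s}P^ud=\frac1T\sum_{u<s}P^uy+y-P^sy ,
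\]
so it suffices to prove that $\E N(y(Z_0))\le C\e^{1/4}$. By reversibility
and antisymmetry, every $f\colon\Omega\to H$ satisfies
\begin{equation}\label{parts}
(Td,f)=-\tfrac T2\,\E\ip{b(Z_0,Z_1)}{\nabla f}\le\cE(f)^{1/2}.
\end{equation}
In particular $\|y\|_\pi^2+\cE(y)=(Td,y)\le\cE(y)^{1/2}$, whence
$\|y\|_\pi\le1$.

For each $\omega$ choose $\gamma(\omega)\in\cA$ with
$\ip{y(\omega)}{\gamma(\omega)}=\sqrt t\,N(y(\omega))$. Put
$\delta=\e^{1/2}$ and $\ell=\lceil\delta t\rceil\le2\delta t$. Below $\beta$
runs through the admissible paths of length $\ell$. Let $w_\beta(\omega)$ be
$1$ if $\beta$ is a subpath of $\gamma(\omega)$ and $0$ otherwise, and put
\[
\xi=\frac1\ell\sum_\beta w_\beta\,\beta,\qquad p_\beta=Rw_\beta .
\]
Then $|\gamma-\xi|^2\le2\ell$, $0\le p_\beta\le1$ and
$\sum_\beta p_\beta\le t$ everywhere. We split $R\xi=\eta+\zeta$, where
\[
\eta=\frac1\ell\sum_\beta(p_\beta-\delta)_+\,\beta,\qquad
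\zeta=\frac1\ell\sum_\beta\min(p_\beta,\delta)\,\beta .
\]
Since $(y,\xi)=(Td,R\xi)$, we have
\begin{equation}\label{three}
\sqrt t\,\E N(y(Z_0))=(y,\gamma)\le\sqrt{2\ell}+(Td,\eta)+(Td,\zeta).
\end{equation}

At each state at most $t/\delta$ of the $p_\beta$ exceed $\delta$. Hence
\[
|\ip{b(Z_0,Z_1)}{\nabla\eta}|\le\frac{\e}{\ell}\Big(\frac tT\Big)^{1/2}
\Big(\frac{2t}\delta\Big)^{1/2}\Big(\sum_\beta|\nabla p_\beta|^2\Big)^{1/2}.
\]
Moreover $\sum_\beta\cE(p_\beta)\le\sum_\beta(\Lambda p_\beta,p_\beta)
=\sum_\beta(w_\beta,p_\beta)\le t$. The identity in \eqref{parts} now gives
\begin{equation}\label{eta}
(Td,\eta)\le\frac{\e\,t^{3/2}}{\ell\sqrt\delta}\le\sqrt{\delta t}.
\end{equation}

To treat $\zeta$, define for every oriented edge $e$
\[
\xi_e=\frac1\ell\sum_{\beta\ni e}w_\beta,\qquad
\zeta_e=\frac1\ell\sum_{\beta\ni e}\min(p_\beta,\delta),
\]
where $\beta\ni e$ means that $\beta$ traverses $e$ in the given direction.
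If $\Lambda f\ge0$ and $\Lambda f'\ge0$, then $\Lambda\min(f,f')\ge0$,
because $P$ is positive. Therefore $\Lambda\zeta_e\ge0$. Since also
$\zeta_e\le R\xi_e$,
\[
\cE(\zeta_e)\le(\Lambda\zeta_e,\zeta_e)\le(\Lambda\zeta_e,R\xi_e)=(\zeta_e,\xi_e).
\]
Fix $\omega$. The number $\xi_e(\omega)$ is at most $1$ and vanishes unless
$\gamma(\omega)\ni e$. Thus $\sum_e\zeta_e(\omega)\xi_e(\omega)$ is at most
the sum of $\min(p_\beta(\omega),\delta)$ over those $\beta$ which share an
oriented edge with $\gamma(\omega)$. The subpaths of $\gamma(\omega)$
contribute at most $\delta t$. Any path $\gamma(\omega')$ contains at most
$2\ell$ of the remaining $\beta$, since each of them must run over an end of
the common part of $\gamma(\omega')$ and $\gamma(\omega)$. As $R$ is
stochastic, the remaining $\beta$ contribute at most $2\ell$. Hence
\[
\cE(\zeta)\le2\sum_e\cE(\zeta_e)\le2(\delta t+2\ell)\le10\,\delta t .
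\]
By \eqref{parts}, \eqref{three} and \eqref{eta} we get
$\E N(y(Z_0))\le C\sqrt\delta=C\e^{1/4}$.
\end{proof}

The second lemma controls the quadratic variation along all admissible paths
at once.

\begin{lemma}\label{qv}
Let $r\le t$, let $I_1,\dots,I_r$ be consecutive intervals of length at most
$2T/r$, and put $S_i=S_{I_i}$. Then
\[
\E\max_{\gamma\in\cA}\sum_{i=1}^r\ip{S_i}{\gamma}^2\le
Ct\,\big(r^{-1/2}+r\e^2\log t\big).
\]
\end{lemma}

\begin{proof}
Say that $i$ {\em touches} a vertex if the vertex lies on an edge $e$ with
$|S_i(e)|>t^{-2}|S_i|$. Each $i$ touches at most $2t^4$ vertices. Let
$\cP_i^-$ consist of the admissible subpaths of those paths whose two
endpoints are touched by indices smaller than $i$. Define $\cP_i^+$ in the
same way with the indices larger than $i$. Both sets have at most $16t^{12}$
elements. The first is determined by the trajectory before $I_i$ and the
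second by the trajectory after $I_i$. We may therefore apply \eqref{max}
conditionally, over $\cP_i^-$ to the first sum in \eqref{LZ} and over
$\cP_i^+$ to the second. It follows that
\[
m_i=\max\{|\ip{S_i}{\gamma}| : \gamma\in\cP_i^-\cap\cP_i^+\}
\qquad(\max\emptyset=0)
\]
satisfies $\E m_i^2\le C\e^2\,t\log t$.

Fix a trajectory and $\gamma\in\cA$. Let $J_i^-$ be the set of edges of
$\gamma$ which lie between two vertices of $\gamma$ touched by indices
smaller than $i$. Define $J_i^+$ likewise with the indices larger than $i$.
The sets $J_i^-$ increase and the sets $J_i^+$ decrease with $i$. Therefore
\[
B_i=(J_{i+1}^-\cap J_{i-1}^+)\setminus(J_i^-\cap J_i^+)\subseteq
(J_{i+1}^-\setminus J_i^-)\cup(J_{i-1}^+\setminus J_i^+)
\]
satisfies $\sum_i\#B_i\le2t$. The set $J_i^-\cap J_i^+$ is empty or is a path
in $\cP_i^-\cap\cP_i^+$. Every edge of $\gamma$ outside
$J_{i+1}^-\cap J_{i-1}^+$ has $|S_i(e)|\le t^{-2}|S_i|$. Hence
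\[
|\ip{S_i}{\gamma}|\le m_i+|S_i|\,(\#B_i)^{1/2}+|S_i|/t ,
\]
and so $\sum_i\ip{S_i}{\gamma}^2\le3\sum_im_i^2+Ct\max_i|S_i|^2$. Finally
$\E\max_i|S_i|^2\le(\sum_i\E|S_i|^4)^{1/2}\le Cr^{-1/2}$ by \eqref{mom}.
\end{proof}

Together the two lemmas yield the estimate needed in Section 2.

\begin{proposition}\label{known}
For every interval $I\subseteq[0,T]$, every map $\gamma\colon\Omega\to\cA$
and either sign,
\[
\E\,|\ip{S_I}{\gamma(Z_I^\pm)}|\le C\e^{1/20}\sqrt t .
\]
\end{proposition}

\begin{proof}
By reversibility it suffices to consider $\gamma=\gamma(Z_I^-)$. Let
$r=\lceil\e^{-1/5}\rceil$ and divide $I$ into $r$ intervals $I_i$ of length
at most $2T/r$, some of which may be degenerate. Put
$\bar S_i=D_{|I_i|}(Z_{I_i}^-)$. The variables
$\ip{S_i-\bar S_i}{\gamma}$ are martingale differences, and their second
moments are at most $\E\ip{S_i}{\gamma}^2$. Lemmas \ref{drift} and \ref{qv}
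give
\begin{align*}
\E|\ip{S_I}{\gamma}|
&\le\sqrt t\sum_i\E N(\bar S_i)+\Big(\E\sum_i\ip{S_i}{\gamma}^2\Big)^{1/2}\\
&\le C\sqrt t\,\big(r\e^{1/4}+r^{-1/4}+\e\sqrt{r\log t}\big).
\end{align*}
Since $\log t\le1/\e$, each term in the bracket is at most $C\e^{1/20}$.
\end{proof}

The last lemma of this section does not involve the chain.

\begin{lemma}\label{hit}
Let $k\ge10$ be an integer with $\log t\le k\le t^{1/5}$, and let $x\in H$
with $|x|\le1$. There is a set of at most $k^6$ vertices which meets every
path $\gamma$ with $|\ip{x}{\gamma}|>k^{-2}\sqrt t$.
\end{lemma}

\begin{proof}
We may assume $x\ne0$. Give the edge $e$ the mass $x(e)^2$. A path as in the
statement has mass larger than $k^{-4}$, and its edges with $|x(e)|<1/t$
carry at most $1/t\le k^{-4}/2$ of it. So it has a subpath of mass at least
$k^{-4}/2$ whose first and last edges satisfy $|x(e)|\ge1/t$. There are at
most $t^2$ such edges, hence at most $4t^4$ such subpaths. Choose $k^6$ edges
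independently, with probabilities proportional to the masses. The probability
that one of the subpaths is missed is at most $4t^4\exp(-k^2/2)<1$. For a
successful choice, take one endpoint of each edge.
\end{proof}

\section{The main results}

We begin with the parameters. Let $L$ be a sufficiently large absolute
integer; no constant $C$ depends on it. For $n\ge1$ and $0\le j<n$ put
\[
k_{n,j}=L^{64000^{\,n^2-j}},\qquad \e_{n,j}=k_{n,j}^{-8000},\qquad
\e_{n,n}=1,\qquad t_n=k_{n,0}^{16000}.
\]
The numbers $k_{n,j}$ are distinct. If $k<k'$ are two of them, then
$k'\ge k^{64000}$ and $k^{100}$ divides the integer $(k')^{1/16}$. We have
$\log k_{n,n-1}\ge64000^n$, and hence $\log t_n\le(\log k_{n,n-1})^2$. It
follows that
\begin{equation}\label{par}
\e_{n,0}=t_n^{-1/2},\qquad \log t_n\le k_{n,j},\qquad
\e_{n,j+1}\ge k_{n,j}^{-1/8},\qquad
\sum_{n}\sum_{j<n}4^{j+1}k_{n,j}^{-1/8}\le1 .
\end{equation}

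Fix $n$ and write $t=t_n$. By a theorem of Erd\H os and Sachs \cite{ES} there
is a 4-regular graph $G_n$ of girth larger than $2t$ whose vertex set $V$ has
at most $\exp(3t)$ elements. Start the simple random walk at a uniformly
chosen vertex, run it for $t$ steps and erase all backtracking. We call the
resulting random path $\Gamma$.

Suppose that some unordered pairs of distinct vertices are {\em marked}. For
$W,W'\subseteq V$ we put $\varphi(W,W')=t^{3\,\#W\,\#W'}$ if $W$ and $W'$ are
disjoint and all pairs $\{v,v'\}$ with $v\in W$, $v'\in W'$ are marked.
Otherwise we put $\varphi(W,W')=0$. For $k=k_{n,j}$,
\begin{equation}\label{phi}
0\le\varphi(W,W')\le\exp(3k^{15})\qquad\mbox{if }\#W,\#W'\le k^7 .
\end{equation}

\begin{lemma}\label{marks}
The marked pairs can be chosen so that the following hold.
\begin{itemize}
\item[(i)] With probability at least $3/4$, no two vertices of $\Gamma$ form
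a marked pair.
\item[(ii)] Let $k=k_{n,j}$, $j<n$. Let $(W,u)$ and $(W',u')$ be independent,
where $W,W'$ are random sets of at most $k^7$ vertices and $u,u'$ are complex
random variables bounded by $1$. Suppose that every vertex belongs to each of
$W$, $W'$ with probability at most $\exp(-k^{18})$. Then
\[
\big|\E\,uu'\big(\varphi(W,W')-1\big)\big|\le8\exp(-k^{17}).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Mark each pair independently with probability $t^{-3}$. A path contains at
most $t^2$ pairs of vertices, so (i) fails with probability at most $4/t$.

Fix $k$ and put $Q=\exp(3k^{15})$, $\lambda=\exp(-k^{17})$ and
$K=\lceil\lambda^{-3}\rceil$. Consider $2K$ pairwise disjoint sets
$W_i,W_l'$ $(1\le i,l\le K)$ of at most $k^7$ vertices each, and signs
$u_i,u_l'$. There are at most $\exp(10Ktk^7)$ such systems. For each system
the variables $\varphi(W_i,W_l')$ are independent, have mean $1$ and lie in
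$[0,Q]$. By Hoeffding's inequality,
\begin{equation}\label{disc}
\Big|K^{-2}\sum_{i,l}u_iu_l'\big(\varphi(W_i,W_l')-1\big)\Big|\le\lambda
\end{equation}
fails with probability at most $2\exp(-2K^2\lambda^2Q^{-2})$. Since
$t\le\exp k$, we have $K\lambda^2Q^{-2}\ge10tk^7$. Hence there is a choice of
marks for which (i) holds and \eqref{disc} holds for all systems and all $n$
values of $k$. By convexity \eqref{disc} then holds for all
$u_i,u_l'\in[-1,1]$.

To prove (ii), assume first that $u$ and $u'$ are real. Take $K$ independent
copies of each of $(W,u)$ and $(W',u')$. The average in \eqref{disc} has
expectation $\E\,uu'(\varphi(W,W')-1)$ and is always bounded by $Q$. The $2K$
sets fail to be pairwise disjoint with probability at most
$2K^2k^7\exp(-k^{18})\le\lambda/Q$. So the expectation has modulus at most
$2\lambda$. The complex case follows by taking real and imaginary parts.
\end{proof}

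We fix such marks for every $n$. A path in $G_n$ is declared admissible if no
two of its vertices form a marked pair. Let $H_n$ and $N_n$ be the
corresponding Hilbert space and seminorm from Section 1.

\begin{definition}
For $x\in H_n$ and $0\le j\le n$ put
$\|x\|_{n,j}=\max\big(|x|,\,N_n(x)/\e_{n,j}\big)$. Let $X_n$ be $H_n$ with
the norm
\[
\|x\|=\min\Big\{\Big(\sum_{j=0}^n4^j\|x_j\|_{n,j}^2\Big)^{1/2} :
x=\sum_{j=0}^nx_j\Big\},
\]
and let $X=\big(\sum_{n\ge1}X_n\big)_2$.
\end{definition}

Clearly $\frac12|x|\le\|x\|\le2^n|x|$ on $X_n$. Given
$y_0,\dots,y_n\in H_n$, we can estimate $\sum_{j<n}y_j$ by putting $y_j$ in
position $j+1$, and estimate $y_n$ separately. By \eqref{par} this gives
\begin{equation}\label{shift}
\Big\|\sum_{j=0}^ny_j\Big\|^2\le8\sum_{j\le n}4^j|y_j|^2
+8\sum_{j<n}4^jk_{n,j}^{1/4}N_n(y_j)^2 .
\end{equation}

One half of our main result can be proved at once.

\begin{theorem}\label{nomarkov}
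$M_2(X_n)\ge2^{n-3}$ for all $n$. Hence $X$ does not have Markov type 2.
\end{theorem}

\begin{proof}
Let $t=t_n$. By the Cauchy--Schwarz inequality,
\[
N_n(x)\le\Big(\sum_{j\le n}4^{-j}\e_{n,j}^2\Big)^{1/2}\|x\|\le2^{1-n}\|x\|.
\]
Each step of the walk lengthens the reduced path by one with probability at
least $3/4$, and otherwise shortens it by one. So the expected length of
$\Gamma$ is at least $t/2$. Lemma \ref{marks}(i) then gives
$\E N_n(\Gamma)\ge\sqrt t/4$, and therefore $\E\|\Gamma\|\ge2^{n-3}\sqrt t$.
On the other hand, an oriented edge $e$, viewed as a vector, satisfies
$\|e\|\le\|e\|_{n,0}=1$.

For a large integer $m$ let $\Omega$ be the set of pairs $(v,z)$, where
$v\in V$ and $z\in H_n$ takes integer values in $[-m,m]$. At $(v,z)$ choose
uniformly one of the four oriented edges $e=(v,v')$. Move to $(v',z+e)$ if
this pair is in $\Omega$, and stay otherwise. The transition matrix is
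symmetric, so with the uniform distribution this is a chain. The map
$x(v,z)=z$ has steps of norm at most $1$. With probability tending to $1$ as
$m\to\infty$, the initial $z$ takes its values in $[-m+t,m-t]$. Given this
event, $x(Z_t)-x(Z_0)$ is distributed as $\Gamma$. Hence
$\E\|\Gamma\|^2\le M_2(X_n)^2\,t$.
\end{proof}

The extension property rests on a change of measure. Consider a chain and let
$\mu$ be its law on $\Omega^{T+1}$. If $r$ divides $T$, the
{\em $r$-intervals} are the $r$ consecutive subintervals of $[0,T]$ of length
$T/r$. A probability measure $\nu$ on $\Omega^{T+1}$ is {\em $r$-Markov} if,
for every endpoint $s$ of an $r$-interval, $(Z_u)_{u\le s}$ and
$(Z_u)_{u\ge s}$ are conditionally independent under $\nu$ given $Z_s$. Such
a measure need not be stationary or reversible.

\begin{proposition}\label{onelevel}
Let $j<n$, $k=k_{n,j}$, and let $T$ be a multiple of $t_n$. Let $b$ be an
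$H_n$-valued form with $\|b\|_{n,j}\le T^{-1/2}$ everywhere. Suppose that
$\nu$ is $k^{100}$-Markov and $\Delta(\nu,\mu)\le k^{-400}$. Then there is a
$k^{1/16}$-Markov probability measure $\nu'\ll\nu$ so that
\[
\Delta(\nu',\nu)\le k^{-1/4}\qquad\mbox{and}\qquad
N_n(S(b))\le2k^{-3/16}\quad\nu'\mbox{-a.s.}
\]
\end{proposition}

\begin{proof}
Write $t=t_n$ and $\e=\e_{n,j}$. Then \eqref{standing} holds and
$\e^{1/20}=k^{-400}$. We call the $k^{100}$-intervals {\em short}, the
$k$-intervals {\em blocks} and the $k^{1/16}$-intervals {\em groups}. When
conditioning we disregard states of probability zero. Put
$a=k^{-2}\sqrt t\ge1$.

\smallskip\noindent{\em Step 1: Transfer of two estimates to $\nu$.}
Let $I$ be an $r$-interval, where $r=k$ or $r=k^{100}$. Expanding the cube
and using \eqref{gauss} and \eqref{mom}, we get
$\E_\nu(1-\exp(-|S_I|^2))^3\le Cr^{-3}+7k^{-400}\le Cr^{-3}$. Hence
\begin{equation}\label{tail}
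\nu\big(|S_I|>r^{-1/4}\big)\le Cr^{-3/2}.
\end{equation}

Next let $J$ be short, let $\gamma\colon\Omega\to\cA$ be any map and put
$\xi=\gamma(Z_J^-)/\sqrt t$. Consider
\begin{align*}
\Psi&=\tfrac12\exp(-|S_J-\xi|^2)+\tfrac12\exp(-|S_J+\xi|^2)
-\exp(-|S_J|^2-|\xi|^2)\\
&=\exp(-|S_J|^2-|\xi|^2)\,\big(\cosh(2\ip{S_J}{\xi})-1\big).
\end{align*}
We have $0\le\Psi\le|\ip{S_J}{\xi}|$, and $\Psi\ge\ip{S_J}{\xi}^2/4$ when
$|S_J|\le1$. Each of the three exponentials is of the kind covered by
\eqref{gauss}, the last one with $Y=(S_J,\xi)\in H_n\oplus H_n$. So
Proposition \ref{known} gives $\E_\nu\Psi\le Ck^{-400}$. Together with
\eqref{tail} this shows that
$\nu(|\ip{S_J}{\xi}|>k^{-110})\le Ck^{-150}$. Define
\[
q_J(\omega)=\max_{\gamma\in\cA}\
\nu\big(|\ip{S_J}{\gamma}|>k^{-110}\sqrt t\ \big|\ Z_J^-=\omega\big).
\]
Taking $\gamma(\omega)$ to be a maximizer we obtain
\begin{equation}\label{q}
\E_\nu\,q_J(Z_J^-)\le Ck^{-150}.
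\end{equation}

\smallskip\noindent{\em Step 2: Long lists of paths.}
Let $I$ be a block, and for each $\omega$ let $\cL(\omega)$ be a set of at
most $\exp(k^{20})$ admissible paths. We claim that, for either sign,
\begin{equation}\label{list}
\nu\big(|\ip{S_I}{\gamma}|>a\ \mbox{for some}\ \gamma\in\cL(Z_I^\pm)\big)\le Ck^{-50}.
\end{equation}
The assumptions are invariant under reversal of time, so we consider $Z_I^-$.
Let $q$ be the sum of $q_J(Z_J^-)$ over the short intervals $J\subseteq I$.
For $\gamma\in\cA$ let $n_\gamma$ be the number of these intervals with
$|\ip{S_J}{\gamma}|>k^{-110}\sqrt t$. An event $A$ of probability at most $p$
satisfies $\E\exp(1_A)\le\exp(2p)$. Since $\nu$ is $k^{100}$-Markov,
successive conditioning gives
\[
\E_\nu\big(\exp(n_\gamma-2q)\mid Z_I^-\big)\le1 .
\]
Thus the probability that $q\le1$ and $n_\gamma\ge2k^{20}$ for some
$\gamma\in\cL(Z_I^-)$ is at most $\exp(2-k^{20})$. By \eqref{q} and
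\eqref{tail}, with probability at least $1-Ck^{-50}$ we have $q\le1$ and
$|S_J|\le k^{-25}$ for all short $J$. Outside the exceptional events every
$\gamma\in\cL(Z_I^-)$ satisfies
\[
|\ip{S_I}{\gamma}|\le\big(k^{100}k^{-110}+2k^{20}k^{-25}\big)\sqrt t\le a ,
\]
which proves \eqref{list}.

\smallskip\noindent{\em Step 3: Unpredictable vertices.}
Let $I$ be a block. If $|S_I|\le1$, let $W_I^0$ be a set given by Lemma
\ref{hit} for $x=S_I$, chosen as a function of $S_I$. Otherwise let
$W_I^0=\emptyset$. Put
\begin{align*}
U_I^\pm(\omega)&=\{v\in V : \nu(v\in W_I^0\mid Z_I^\pm=\omega)>\exp(-k^{19})\},\\
W_I&=W_I^0\setminus\big(U_I^-(Z_I^-)\cup U_I^+(Z_I^+)\big).
\end{align*}
Then $W_I$ depends only on the trajectory in $I$, has at most $k^6$ elements,
and for either sign
\begin{equation}\label{atoms}
\nu(v\in W_I\mid Z_I^\pm)\le\exp(-k^{19})\qquad\mbox{for all }v\in V.
\end{equation}
Each $U_I^\pm(\omega)$ has at most $k^6\exp(k^{19})$ elements. So the set
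$\cL_I^\pm(\omega)$ of admissible paths with both endpoints in
$U_I^\pm(\omega)$ has at most $\exp(k^{20})$ elements. Let $\cG_I$ be the
event that $|S_I|\le k^{-1/4}$ and $|\ip{S_I}{\gamma}|\le a$ for all
$\gamma\in\cL_I^-(Z_I^-)\cup\cL_I^+(Z_I^+)$. By \eqref{tail} and
\eqref{list}, the intersection $\cG$ of all the $\cG_I$ satisfies
\begin{equation}\label{good}
\nu(\cG)\ge1-Ck^{-1/2}.
\end{equation}
We claim that on $\cG_I$
\begin{equation}\label{eleven}
|\ip{S_I}{\gamma}|\le11a\qquad\mbox{for every admissible $\gamma$ which misses $W_I$.}
\end{equation}
Call $|\ip{S_I}{\beta}|$ the weight of a subpath $\beta$ of $\gamma$. A
subpath which misses $W_I^0$ has weight at most $a$, and so has a single
edge. Hence a subpath with no interior vertex in $W_I^0$ has weight at most
$3a$. We may assume that $\gamma$ meets $W_I^0$, say in $v_1,\dots,v_s$ in
this order. Give each $v_i$ a sign for which $v_i\in U_I^\pm(Z_I^\pm)$. The
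subpath between two vertices of the same sign has weight at most $a$. If
$v_1$ and $v_s$ have different signs, there is an $i$ so that $v_i$ has the
sign of $v_1$ and $v_{i+1}$ has the sign of $v_s$. In either case the subpath
from $v_1$ to $v_s$ has weight at most $a+3a+a$. The two end pieces of
$\gamma$ add at most $6a$, and \eqref{eleven} follows.

\smallskip\noindent{\em Step 4: The new measure.}
Let $I_1,\dots,I_k$ be the blocks in order. Write $W_i=W_{I_i}$, and let
$W_i'$ be the union of the $W_l$ over those $l>i$ for which $I_l$ lies in the
same group as $I_i$. Put
\[
\rho_i=1_{\cG}\prod_{l=i}^k\varphi(W_l,W_l'),\qquad 1\le i\le k+1 .
\]
Let $\chi$ be a product test. Then
$\chi(\rho_i-\rho_{i+1})=\chi\rho_{i+1}\,(\varphi(W_i,W_i')-1)$. Condition on
$Z_{I_i}^+$, which makes the past and the future independent. By
\eqref{phi}, $\chi\rho_{i+1}$ is the product of a function of the past
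bounded by $1$ and a function of the future bounded by $\exp(3k^{16})$. The
set $W_i$ depends on the past and $W_i'$ on the future, and both have at most
$k^7$ elements. By \eqref{atoms} and the Markov property, each of them
contains a given vertex with conditional probability at most
$k\exp(-k^{19})\le\exp(-k^{18})$. Lemma \ref{marks}(ii) therefore gives
\[
|\E_\nu\,\chi(\rho_i-\rho_{i+1})|\le8\exp(3k^{16}-k^{17}).
\]
We sum over $i$ and use $\rho_{k+1}=1_\cG$ together with \eqref{good}. For
every product test, and in particular for $\chi=1$, we find
\[
|\E_\nu\chi\rho_1-\E_\nu\chi|\le Ck^{-1/2}.
\]
Hence $\nu'=\rho_1\nu/\E_\nu\rho_1$ is a probability measure with
$\Delta(\nu',\nu)\le Ck^{-1/2}\le k^{-1/4}$. It is $k^{1/16}$-Markov, because
$\rho_1$ is a product of functions each of which depends on the trajectory in
one group only.

Finally consider a trajectory with $\rho_1>0$. It belongs to $\cG$. If $I$
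and $I'$ are different blocks of one group, then every vertex of $W_I$ forms
a marked pair with every vertex of $W_{I'}$. So an admissible path meets
$W_I$ for at most one block $I$ in each group. For these blocks we use
$|S_I|\le k^{-1/4}$, and for the others we use \eqref{eleven}. This gives
\[
N_n(S(b))\le k^{1/16}k^{-1/4}+11k^{-1}\le2k^{-3/16}.
\]
\end{proof}

We apply this to all levels, starting with the finest one.

\begin{proposition}\label{alllevels}
Let $T$ be a multiple of $t_m$, and let
$x\colon\Omega\to X_1\oplus\dots\oplus X_m\subseteq X$ satisfy
$\|x(\omega)-x(\omega')\|\le T^{-1/2}$ whenever $P(\omega,\omega')>0$. Then
there are a normalized form $b$ and a probability measure $\nu$ with
$\Delta(\nu,\mu)\le1/L$ so that
\[
\|x(Z_T)-x(Z_0)\|^2\le8|S(b)|^2+8\qquad\nu\mbox{-a.s.}
\]
\end{proposition}

\begin{proof}
Choose an optimal decomposition of each coordinate of each increment of $x$,
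using opposite decompositions for opposite increments. This gives
$H_n$-valued forms $b_{n,j}$, $0\le j\le n\le m$, with
\[
\sum_{n,j}4^j\|b_{n,j}\|_{n,j}^2\le1/T ,
\]
so that $\mu$-a.s.\ the $n$th coordinate of $x(Z_T)-x(Z_0)$ is
$\sum_jS(b_{n,j})$. The form $b=(2^jb_{n,j})_{n,j}$, with values in the
Hilbert direct sum, is normalized.

Starting from $\mu$, apply Proposition \ref{onelevel} successively to the
forms $b_{n,j}$ with $j<n$, in the order of decreasing $k_{n,j}$. When the
value $k$ is reached, the current measure is $k^{100}$-Markov, and its
distance from $\mu$ is at most $2k^{-16000}\le k^{-400}$. So the proposition
applies at every stage. The final measure $\nu$ satisfies
$\Delta(\nu,\mu)\le1/L$ and is absolutely continuous with respect to all the
earlier ones. Thus $\nu$-a.s.\ $N_n(S(b_{n,j}))\le2k_{n,j}^{-3/16}$ for all
$j<n\le m$. The assertion follows from \eqref{shift} and \eqref{par}.
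\end{proof}

The next proposition adapts the duality argument of \cite{Ba}, with
Proposition \ref{alllevels} in the place of Markov type 2.

\begin{proposition}\label{approx}
There is an absolute constant $K$ with the following property. Let
$A\subseteq X$ be finite, let $\cH$ be a Hilbert space, and let
$g\colon A\to\cH$ satisfy $|g(x)-g(y)|\le\|x-y\|+1$ for all $x,y\in A$. Then
there is a $K$-Lipschitz map $F\colon A\to\cH$ with $|F-g|\le K$.
\end{proposition}

\begin{proof}
Let $\cC$ be the set of unordered pairs in $A$ with $0<\|x-y\|\le1$. Let
$\lambda$ be the least number for which some $F\colon A\to\cH$ satisfies
\[
|F-g|\le\lambda,\qquad |F(x)-F(y)|\le\lambda\|x-y\|\quad\mbox{for }\{x,y\}\in\cC .
\]
The minimum exists, since we may project onto the span of $g(A)$. Fix such an
$F$. By the assumption on $g$ it is $(2\lambda+2)$-Lipschitz on all of $A$.
So it suffices to bound $\lambda$, and we may assume $\lambda>0$.

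The functions $|F'(x)-g(x)|^2$ and $|F'(x)-F'(y)|^2/\|x-y\|^2$ are convex in
$F'$, and their maximum is always at least $\lambda^2$. By the separation
theorem there are nonnegative weights $a_x$, $c_{xy}$ of total sum $1$ so
that for all $F'\colon A\to\cH$
\begin{equation}\label{dual}
\lambda^2\le\sum_{x\in A}a_x|F'(x)-g(x)|^2
+\sum_{\{x,y\}\in\cC}c_{xy}\frac{|F'(x)-F'(y)|^2}{\|x-y\|^2}.
\end{equation}

Choose $m$ so that every point of $A$ is within distance $1$ of its
projection onto $X_1\oplus\dots\oplus X_m$. Choose a multiple $T$ of $t_m$
with $\sqrt T\|x-y\|\ge1$ for all $\{x,y\}\in\cC$. Divide the segment of each
such pair into $n_{xy}=\lceil\sqrt T\|x-y\|\rceil\le2\sqrt T\|x-y\|$ equal
parts. Let $\Omega$ consist of $A$ and the new division points, those of
different pairs being regarded as distinct. Let $z(\omega)\in X$ be the
position of $\omega$. Extend $F$ and $g$ affinely along the segments, and put
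$a_\omega=0$ for $\omega\notin A$. Then $|F-g|\le\lambda$ on $\Omega$. For
every $\omega$ there is an $x\in A$ with $\|z(\omega)-x\|\le\frac12$ and
$|g(\omega)-g(x)|\le1$. Therefore
\begin{equation}\label{coarse}
|g(\omega)-g(\omega')|\le\|z(\omega)-z(\omega')\|+4\qquad\mbox{for all }\omega,\omega'\in\Omega .
\end{equation}

Put $\kappa(\omega,\omega')=c_{xy}n_{xy}/(T\|x-y\|^2)$ if $\omega,\omega'$
are neighbouring points on the segment of $\{x,y\}$, and
$\kappa(\omega,\omega')=0$ otherwise. The sum of $\kappa$ over ordered pairs
is at most $8\sum c_{xy}$. Hence there is a strictly positive probability
vector $\pi$ with
\[
17\pi(\omega)\ge a_\omega+2\sum_{\omega'}\kappa(\omega,\omega').
\]
The formula $P(\omega,\omega')=\kappa(\omega,\omega')/(17\pi(\omega))$,
$\omega\ne\omega'$, defines a chain with $P(\omega,\omega)\ge\frac12$. The
spectrum of $P$ thus lies in $[0,1]$. The steps of $z$ and of $F/\lambda$
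have norm at most $T^{-1/2}$.

By \eqref{dual} and the Cauchy--Schwarz inequality on each segment,
$\lambda^2\le17(\|F'-g\|_\pi^2+\cE(F'))$ for every $F'\colon\Omega\to\cH$. We
take $F'=P^Tg$. For $0\le s\le1$ we have $T(1-s)s^T\le1-s^T$, and hence
$(1-s^T)^2+T(1-s)s^{2T}\le1-s^T$. The spectral theorem gives
\[
\lambda^2\le17\,(g-P^Tg,g)=\tfrac{17}2\,\E|g(Z_T)-g(Z_0)|^2 .
\]
Let $Y=(g(Z_T)-g(Z_0))/\lambda$. Then $\E|Y|^2\ge2/17$. Also
$\E|Y|^6\le C$, by $|F-g|\le\lambda$ and \eqref{mom} applied to the
increments of $F/\lambda$. By the Paley--Zygmund inequality there is an
absolute constant $c>0$ with $\E_\mu\exp(-|Y|^2)\le1-4c$.

Let $x$ be the projection of $z$ onto $X_1\oplus\dots\oplus X_m$, and take
$b$ and $\nu$ from Proposition \ref{alllevels}. By \eqref{mom} there is an
absolute $\theta>0$ with $\E_\mu\exp(-\theta|S(b)|^2)\ge1-c$. Since $c$ does
not depend on $L$, we may assume $L\ge1/c$. Then \eqref{gauss} gives
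\[
\E_\nu\big(\exp(-\theta|S(b)|^2)-\exp(-|Y|^2)\big)\ge c .
\]
So the integrand is at least $c$ on some trajectory of positive
$\nu$-measure. On this trajectory $|S(b)|\le C$ and $|Y|^2\ge c$. By
\eqref{coarse} and Proposition \ref{alllevels},
\[
\sqrt c\,\lambda\le|g(Z_T)-g(Z_0)|\le\|x(Z_T)-x(Z_0)\|+6\le C .
\]
\end{proof}

It remains to glue the different scales, which is done as in the Whitney type
arguments of \cite{JLS,LN}.

\begin{theorem}\label{main}
The separable Banach space $X$ fails Markov type 2, and $\ext(X,\cH)\le C$
for every Hilbert space $\cH$.
\end{theorem}

\begin{proof}
The first assertion is Theorem \ref{nomarkov}. For the second, let
$\emptyset\ne B_0\subseteq B\subseteq X$ be finite sets and let
$f\colon B_0\to\cH$ be 1-Lipschitz. For $x\in B$ let $\delta(x)$ be the
distance from $x$ to $B_0$, and let $g(x)$ be the value of $f$ at a nearest
point. Then
\begin{equation}\label{near}
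|g(x)-g(y)|\le\|x-y\|+\delta(x)+\delta(y).
\end{equation}
For $i\in\mathbb Z$ put $A_i=\{x\in B : \delta(x)\le2^{i+2}\}$. After scaling,
Proposition \ref{approx} gives $K$-Lipschitz maps $F_i\colon A_i\to\cH$ with
$|F_i-g|\le2^{i+3}K$. The functions $\psi_i=(1-|\log_2\delta-i|)_+$ form a
partition of unity on $B\setminus B_0$, and $\psi_i(x)\ne0$ only if
$2^{i-1}<\delta(x)<2^{i+1}$. Put $F=f$ on $B_0$ and $F=\sum_i\psi_iF_i$ on
$B\setminus B_0$. Then $|F-g|\le16K\delta$ on $B$.

Let $x,y\in B$ with $\delta(y)\le\delta(x)$. If $\|x-y\|\ge\delta(x)/2$, then
\eqref{near} gives $|F(x)-F(y)|\le(64K+5)\|x-y\|$. Otherwise
$\delta(y)>\delta(x)/2$, and at most four indices $i$ have
$\psi_i(x)+\psi_i(y)>0$. For each of them $x,y\in A_i$,
$|F_i(x)-g(x)|\le16K\delta(x)$ and
$|\psi_i(x)-\psi_i(y)|\le3\|x-y\|/\delta(x)$. Since
\[
F(x)-F(y)=\sum_i\psi_i(y)\big(F_i(x)-F_i(y)\big)
+\sum_i\big(\psi_i(x)-\psi_i(y)\big)\big(F_i(x)-g(x)\big),
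\]
we get $|F(x)-F(y)|\le193K\|x-y\|$. Thus $f$ has a $C$-Lipschitz extension to
$B$.

Now let $f$ be 1-Lipschitz on an arbitrary nonempty set $M\subseteq X$, and
fix $x_0\in M$. For every finite $B\subseteq X$ containing $x_0$, extend
$f|_{M\cap B}$ to $B$ as above. These extensions are pointwise bounded. Their
pointwise weak limit, along an ultrafilter refining the order by inclusion,
is a $C$-Lipschitz extension of $f$ to $X$.
\end{proof}

Naor \cite[Corollary 7]{Na} proved that $\ext(M,L_p)^{p/q}\le C\,\ext(M,L_q)$
for every separable complete metric space $M$ and all $1\le p\le q<\infty$.
With $q=2$ this yields:

\begin{corollary}
$\ext(X,L_p)\le C$ for all $1\le p\le2$. Hence Markov type 2 is not necessary
for Lipschitz extension into any of these spaces.
\end{corollary}

\section{The type and smoothness of $X$}

Here we show that $X$ misses Markov type 2 only narrowly.

\begin{theorem}
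$X$ is of type 2.
\end{theorem}

\begin{proof}
It suffices to bound the type 2 constants of the $X_n$. We decompose each
vector optimally and apply \eqref{shift}. The Hilbert norms there are handled
by orthogonality, so only the following remains. Let $j<n$, $t=t_n$,
$k=k_{n,j}$, $\e=\e_{n,j}$, let $\sum_i\|x_i\|_{n,j}^2\le1$, and let
$y=\sum_i\sigma_ix_i$ with independent random signs $\sigma_i$. We have to
show that $\E N_n(y)^2\le Ck^{-1/4}$.

Call an edge large if $\sum_ix_i(e)^2\ge t^{-4}$ and small otherwise. There
are at most $t^4$ large edges, so at most $4t^8$ admissible paths begin and
end with a large edge. Every admissible path consists of at most one of these
and at most $t$ small edges. The graph has at most $2\exp(3t)$ edges.
Applying \eqref{max} to these paths and to the small edges, we get
\[
\E N_n(y)^2\le C\e^2\log t+2t\,\E\max_{e\ \mathrm{small}}y(e)^2
\le C\e^2\log t+Ct^{-2}\le Ck^{-1/4}.
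\]
\end{proof}

For the last result we need a theorem of Pisier \cite[Section 3]{Pi}. Let
$1<q\le2$, and suppose that for some constant $K$ all finite martingale
difference sequences in a Banach space satisfy
\[
\Big\|\sum_{i=1}^rd_i\Big\|_{L_2}\le Kr^{1/q}\max_i\|d_i\|_{L_\infty}.
\]
Then for every $1<p<q$ the space has an equivalent norm whose modulus of
smoothness is of power type $p$.

\begin{theorem}
For every $1<p<2$ the space $X$ has an equivalent norm whose modulus of
smoothness is of power type $p$. In particular $X$ is superreflexive and has
Markov type $p$.
\end{theorem}

\begin{proof}
By Pisier's theorem it suffices to prove that martingale differences
$d_1,\dots,d_r$ in $X_n$ satisfy
\[
\E\Big\|\sum_{i=1}^rd_i\Big\|^2\le C(\log2r)^2\sum_{i=1}^r\E\|d_i\|^2 ,
\]
since this inequality passes to the $\ell_2$-sum. If $r>k_{n,n-1}$, then
$2^n\le\log r$, and the inequality follows from
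$\frac12|x|\le\|x\|\le2^n|x|$.

Let $r\le k_{n,n-1}$. Decompose each value of $d_i$ optimally and subtract
conditional expectations. This writes $d_i=\sum_jd_{i,j}$, where
$(d_{i,j})_i$ is a martingale difference sequence for every $j$ and
$\sum_j4^j\E\|d_{i,j}\|_{n,j}^2\le4\E\|d_i\|^2$. Put $y_j=\sum_id_{i,j}$.
Then $\E|y_j|^2=\sum_i\E|d_{i,j}|^2$, and for $j<n$
\[
k_{n,j}^{1/4}N_n(y_j)^2\le k_{n,j}^{1/4}\,r\,\e_{n,j}^2\sum_i\|d_{i,j}\|_{n,j}^2
\le\sum_i\|d_{i,j}\|_{n,j}^2 .
\]
The inequality now follows from \eqref{shift}. Finally, a space whose modulus
of smoothness is of power type $p$ has Markov type $p$ by \cite{NPSS}.
\end{proof}

\end{document}
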